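# Undecidability with one and two relators, and the unrecognizability of the 4-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group with two generators and two relators that contains every finitely presented group. In particular, it has unsolvable word problem. The same method shows that no algorithm decides whether a triangulated closed 4-manifold is homeomorphic to $S^4$. We also give a one-relator group with unsolvable subgroup membership problem.

## 1. Introduction

Delgado, Ventura and Zakharov [DVZ] define the order $\mathrm{Ord}_H(g)$ of an element relative to a subgroup $H$. It is the least $j\ge1$ with $g^j\in H$, or $0$ if there is none. Deciding whether it equals $1$ is the membership problem, and for $H=1$ it is the word problem. They compute relative orders in free groups, and obtain negative results from the constructions of Higman and Mihailova.

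How many relators does it take to make these problems unsolvable? We give the exact answers: one for relative order and membership, and two for the word problem.

### Previous results

* **Word problem.** Magnus solved it for one-relator groups in 1932. Borisov [Bor] gave an unsolvable example with 12 relators, and Kegel, Li and Ren [KLR] recently reached 9. The two-relator case is Problem A1 of [BMS]; see also [LN]. For a group containing all finitely presented groups, the best bound I know is Valiev's 21 relators (see [NB]).
* **4-manifolds.** Novikov proved that $S^n$ is unrecognizable for $n\ge5$, and the case $n=4$ has remained open. By [KLR], improving on Markov, Gordon and Tancer, $\#_7(S^2\times S^2)$ is unrecognizable up to homeomorphism, and $\#_9(S^2\times S^2)$ up to PL homeomorphism. They report that Gordon has reached $\#_8$ in the PL case.
* **Membership.** Subgroup membership in one-relator groups has been open. Gray [Gra] proved that *submonoid* membership can be unsolvable there. Kazachkov [Kaz] recently proved that subgroup membership is unsolvable in the right-angled Artin group of the pentagon.

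### New results

**Theorem A.** *There is a group with two generators and two relators that contains every finitely presented group. In particular, it has unsolvable word problem.*

By Higman's theorem, a finitely generated group therefore embeds in a two-relator group if and only if it is recursively presented.

**Theorem B.** *No algorithm decides whether a triangulated closed PL 4-manifold is homeomorphic to $S^4$, even if the input is known to be an integral homology sphere. Consequently, no closed connected PL 4-manifold is recognizable up to homeomorphism.*

**Theorem C.** *Let $\Delta=\langle a,t\mid[a,t^{-1}at]\rangle$ and $\Gamma=\langle a,s\mid[a,s^{-2}as^2]\rangle$.*

1. *There is a finitely generated $U\le\Delta$ for which it is undecidable whether $\mathrm{Ord}_U(g)=0$.*
2. *There is a finitely generated $H\le\Gamma$ with unsolvable membership problem.*

Theorem B does not settle recognition of $S^4$ up to *PL* homeomorphism. It does show that an algorithm for that problem would disprove the smooth 4-dimensional Poincaré conjecture.

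### Tools and sources

We write $u^v=v^{-1}uv$ and $[u,v]=u^{-1}u^v$. Besides standard facts about amalgams, HNN extensions and group homology, Theorems A and B use the Novikov–Boone theorem and the following results.

* **(T1)** Some finitely presented group $G$ with $H_1(G)=H_2(G)=0$ contains every finitely presented group [BDM; see also Bri].
* **(T2)** Every countable group embeds in a simple group generated by two elements of order 7. This is a case of Schupp's theorem [Sch].
* **(T3)** A closed simply connected 4-manifold of Euler characteristic 2 is homeomorphic to $S^4$ [Fre].

Packing many relations into one long relation goes back to Matiyasevich's work on semigroups. Separating them with commuting conjugates is in the spirit of the Neumann–Neumann embedding theorem. Deriving torsion from two elements that conjugate each other into powers is a classical device. Section 4 uses Markov's surgery construction and an Adian–Rabin commutator.

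Section 5 builds on Kazachkov's encoding of counter machines by arithmetic progressions and double cosets, which has its origin in work of Conway. It also uses the Euler-tour method of Sipser and of Lange, McKenzie and Tapp [LMT].

## 2. Encoding a presentation in two commutators

Fix $G=\langle y_1,\dots,y_r\mid R_1,\dots,R_l\rangle$ as in (T1). Choose a prime $p>3l$ with $p\equiv-1\pmod{84}$, and put
$$n=343\,p^4,\qquad m=147\,p^3(p-1)/2 .$$
The squares of units modulo $343=7^3$ and modulo $p^4$ form cyclic groups of the coprime odd orders $147$ and $p^3(p-1)/2$. Choose an even integer $k>0$ that generates the squares of units both modulo $7^4$ and modulo $p^5$. Then:

* **(N1)** The number $m$ is odd, $k$ has order $m$ modulo $n$, and the powers of $k$ are exactly the squares of units modulo $n$.
* **(N2)** Both $(k^m-1)/n$ and $k^2-1$ are coprime to $n$.
* **(N3)** Every unit modulo $p^2$ has the form $\pm k^i$, since $p\equiv3\pmod4$.

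**Lemma 1.** *There is a group $L$ generated by elements $\alpha,\beta$ of orders $343$ and $p^4$, with an automorphism $\phi$ raising both to the $k$-th power, such that the elements $\alpha_i=\alpha^{\beta^i}$ satisfy:*

1. *$\langle\alpha_0,\alpha_{p^2}\rangle=\langle\alpha_0\rangle\times\langle\alpha_{p^2}\rangle$;*
2. *for suitable words $X_1,\dots,X_r$ in two variables, $y_j\mapsto X_j(\alpha_0^{49},\alpha_{p^3}^{49})$ defines an embedding of $G$.*

*Proof.* By (T2), $G$ lies in a nonabelian simple group $T=\langle\tau,\tau'\rangle$ with $\tau,\tau'$ of order 7. Adjoin 49-th roots of $\tau$ and $\tau'$ by amalgamation, obtaining a group $T^+$.

Write
$$\langle\alpha\mid\alpha^{343}\rangle*\langle\beta\mid\beta^{p^4}\rangle=N\rtimes\langle\beta\rangle,$$
where $N$ is the free product of the groups $\langle\alpha_i\rangle$ for $i\in\mathbb Z/p^4$. Let $\phi$ raise $\alpha$ and $\beta$ to the $k$-th power. Then $\phi$ and conjugation by $\beta$ generate a finite group $\Phi$ of automorphisms of $N$. Each has the form $\alpha_i\mapsto\alpha_{\lambda i+j}^{\lambda}$ with $\lambda$ coprime to $n$.

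Define $\pi\colon N\to T^+$ by sending $\alpha_0$ and $\alpha_{p^3}$ to the two roots, and every other $\alpha_i$ to $1$. Put
$$N_0=\bigcap_{f\in\Phi}\ker(\pi\circ f),\qquad L=(N/N_0)\rtimes\langle\beta\rangle .$$
The automorphism $\phi$ descends to $L$, and $\pi$ descends to $N/N_0$.

Each $f\in\Phi$ sends the indices $0$ and $p^2$ to indices whose difference is not divisible by $p^3$. So $\pi\circ f$ kills at least one of $\alpha_0,\alpha_{p^2}$, and these elements commute in $L$. Also, $\pi$ is injective on $\langle\alpha_0\rangle$ and kills $\alpha_{p^2}$. This proves (1) and shows that $\alpha$ has order 343.

Let $P=\langle\alpha_0^{49},\alpha_{p^3}^{49}\rangle\le N$ and $K_f=P\cap\ker(\pi\circ f)$. Then $P/K_1\cong T$, and each image $\pi(f(P))\cong P/K_f$ is cyclic or equal to $T$. Hence $K_f$ is never properly contained in $K_1$. If $K_f\ne K_1$, simplicity therefore gives $\pi(K_f)=T$.

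If two normal subgroups of $P$ map onto the perfect group $T$, then so does their commutator, and hence their intersection. Thus the intersection $K$ of the finitely many $K_f\ne K_1$ maps onto $T$. Choose $X_j\in K$ with $\pi(X_j)=y_j$.

Each $R_i(X_1,\dots,X_r)$ lies in $K\cap K_1\le N_0$. So $y_j\mapsto X_j$ defines a homomorphism $G\to L$. Composing with $\pi$ shows that it is injective. ∎

For any three elements $x,a,b$ of a group, define
$$\begin{gathered}
g=x^3,\qquad A=a^{49},\qquad B=b^{p^2},\qquad e_i=A^{x^{-1}B^i},\qquad u_j=X_j(e_0,e_p),\\
W=\prod_{j=1}^{l}R_j(u_1,\dots,u_r)^{B^{3j}},\qquad Y_1=a^{x^{-1}Bx},\qquad Y_2=b^{W}.
\end{gathered}\tag{1}$$
Call $(x,a,b)$ a **frame** if
$$a^{343}=b^{p^4}=[a,b]=1,\qquad a^g=a^k,\qquad b^g=b^k .$$

By (N1) we can fix powers $\gamma_1,\gamma_2$ of $g$ that act in every frame by
$$\gamma_1\colon(a,b)\mapsto(aA,\,b),\qquad\gamma_2\colon(a,b)\mapsto(a,\,bB).$$
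Both commute with $x$, $a^7$ and $B$, and hence with every $u_j$ and with $W$. Therefore
$$Y_1^{\gamma_1}=A^{B^x}Y_1,\qquad Y_1^{\gamma_2}=Y_1,\qquad Y_2^{\gamma_1}=Y_2,\qquad Y_2^{\gamma_2}=Y_2B^W.\tag{2}$$

**Lemma 2.** *If a frame satisfies $[A,A^{B^x}]=[B,B^W]=1$, then every $R_j(u_1,\dots,u_r)$ is central in $\langle u_1,\dots,u_r\rangle$.*

*Proof.* Conjugating the first relation by $x^{-1}$ gives $[e_0,e_1]=1$. We have $e_i^7=1$ and $e_i^{\,g}=e_{ki}^{\,k}$, with indices read modulo $p^2$. So $e_0$ commutes with $e_\lambda$ for every power $\lambda$ of $k$. Conjugating by powers of $B$ and using (N3), we find that $e_i$ and $e_j$ commute whenever $i\not\equiv j\pmod p$.

Thus the $p$ subgroups $E_j=\langle e_i:i\equiv j\bmod p\rangle$ commute pairwise, and $E_j^B=E_{j+1}$. All the $u_i$ lie in $E_0$, so the $j$-th factor of $W$ lies in $E_{3j}$.

Since $B^W=B\,(W^B)^{-1}W$, the second relation says that $B$ commutes with $(W^B)^{-1}W$. Equivalently,
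$$W=W^B\,(W^{B^2})^{-1}\,W^B .$$
The right side involves only the subgroups $E_{3i+1}$ and $E_{3i+2}$ with $1\le i\le l$. The integers $3,\dots,3l+2$ are distinct modulo $p$. Hence the $j$-th factor of $W$ is a product of elements of subgroups other than $E_{3j}$, and so it centralizes $E_{3j}$. Now conjugate by $B^{-3j}$. ∎

The next lemma supplies frames in which $G$ survives.

**Lemma 3.** *For each $q\ge1$ there is a group $S_q=L^3\rtimes\langle x\rangle$, with $x$ of order $3mq$ and $x^{3m}$ central, containing a frame $(x,a,b)$ such that:*

1. *$y_j\mapsto u_j$ embeds $G$, and hence $W=1$ and $Y_2=b$;*
2. *$\langle a,b,Y_1\rangle=\langle a\rangle\times\langle b\rangle\times\langle Y_1\rangle\le L^3$, with factors of orders $343$, $p^4$ and $343$;*
3. *if $n\mid D$ and $D/n$ is coprime to $n$, then $\langle a,b\rangle$ has a generator $d$ with $d^{D/343}=a$ and $d^{D/p^4}=b$.*

*Proof.* Let $(v_1,v_2,v_3)^x=(\phi(v_3),v_1,v_2)$. Then $x^3$ acts by $\phi$ in each coordinate, and $\phi^m=1$. Take $a=(1,\alpha,1)$ and $b=(\beta,1,1)$. We get
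$$e_i=(\alpha_{p^2i}^{49},1,1),\qquad Y_1=(1,\alpha_{p^2},1).$$
Now (1) and (2) follow from Lemma 1, and (3) from the Chinese remainder theorem. ∎

## 3. Proof of Theorem A

Put $D=(k^m-1)(k-1)$. By (N2), $D/n$ is an integer coprime to $n$. In the free group on $x,\theta$, set
$$g=x^3,\quad t=g^\theta,\quad c=g^m,\quad d=t^m=c^\theta,\quad a=d^{D/343},\quad b=d^{D/p^4}.$$
Form the words (1), let $Y=Y_1Y_2b^{-1}$, and define
$$Q=\langle\,x,\theta\mid c^{\,t}=c^k,\ \ \theta^2=Y\,\rangle .$$
It suffices to embed $G$ in $Q$.

**Step 1: in $Q$, the triple $(x,a,b)$ is a frame, and $Y$ commutes with $a$ and $b$.**

As a word in $x$ and $t$, the word $Y$ has $t$-exponent sum $\sigma=mD/343$. The element $x$ commutes with $c$, and $t$ conjugates $c^{k^i}$ to $c^{k^{i+1}}$ for all $i\ge0$. So, for $j$ larger than the length of this word,
$$(c^{k^j})^Y=c^{k^{j+\sigma}}.\tag{3}$$

Let $d_0=d^{k^j}$. Conjugation by $\theta$ takes $g$ to $t$. By (3) and $\theta^2=Y$, it takes $d_0$ to a power of $c$. The first defining relation therefore gives $d_0^{\,g}=d_0^{\,k}$. It follows that
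$$d_0^{\,k^m-1}=d_0^{-1}d_0^{\,c}=(c^{d_0})^{-1}c .$$
This element lies in $\langle c\rangle$, because $d_0$ is a positive power of $t$. So it commutes with $g$. But $g$ raises it to the $k$-th power, and hence $d_0^{\,D}=1$.

The elements $c,d,d_0$ are conjugate, so $c^D=d^D=1$. As $k$ is coprime to $D$, we may cancel the exponents $k^j$, obtaining $d^g=d^k$ and $c^Y=c^{k^\sigma}$. Thus $(x,a,b)$ is a frame.

Since $\theta$ commutes with $Y=\theta^2$, we also have $d^Y=d^{k^\sigma}$. Finally, $m\mid\sigma$ gives $k^\sigma\equiv1\pmod n$. So $Y$ commutes with $a$ and $b$.

**Step 2: the relators of $G$ become central.**

Let $C$ be the centralizer of $\langle a,b\rangle$ in $Q$. It is normalized by $g$, and it contains $Y_1Y_2=Yb$. By (2) it also contains
$$(Y_1Y_2)^{\gamma_1}=A^{B^x}Y_1Y_2\qquad\text{and}\qquad(Y_1Y_2)^{\gamma_2}=Y_1Y_2B^W .$$
Hence $A^{B^x},B^W\in C$. By Lemma 2, every $R_j(u_1,\dots,u_r)$ is central in $\widetilde G=\langle u_1,\dots,u_r\rangle\le Q$.

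**Step 3: the assignment $u_j\mapsto y_j$ defines a homomorphism $\widetilde G\to G$.**

In the group $S_n$, let $c=x^{3m}$ and take $d$ from Lemma 3(3). Both have order $n$, and $S_n$ contains the direct product
$$V=\langle c\rangle\times\langle d\rangle\times\langle Y_1\rangle .$$
Let $V^+=(\langle c\rangle\times\langle d\rangle)\rtimes\langle\theta\rangle$, where $\theta$ has order 686 and swaps $c$ and $d$. Embed $V$ in $V^+$ by identifying $Y_1$ with $\theta^2$, and form the amalgam $S_n*_VV^+$.

In the amalgam, $t=g^\theta$ satisfies $t^m=c^\theta=d$. So the words $a,b$ take the values given in Lemma 3. Hence $Y=Y_1=\theta^2$, and
$$c^{\,t}=c^{\theta^{-1}g\theta}=(d^{\,g})^\theta=(d^k)^\theta=c^k .$$
Thus $Q$ maps to the amalgam. By Lemma 3(1), this map restricts to the required homomorphism.

**Step 4: splitting.**

The map $\widetilde G\to G$ is onto, and its kernel is normally generated by the elements $R_j(u_1,\dots,u_r)$. By Step 2 it is a central extension. Since $H_1(G)=H_2(G)=0$, the universal coefficient theorem shows that every central extension of $G$ splits. Hence $G$ embeds in $Q$. ∎

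**Corollary.** *Triviality is undecidable for presentations with two generators and three relators. The manifold $\#_2(S^2\times S^2)$ is unrecognizable up to PL homeomorphism.*

*Proof.* We use two reductions of Gordon [Gor], in the form given in [KLR, §§1.2–1.3].

* Suppose a $j$-relator presentation has unsolvable word problem and a generator that is trivial in the abelianization. Then triviality is undecidable for 2-generator $(j+1)$-relator presentations.
* This conclusion implies that $\#_j(S^2\times S^2)$ is PL unrecognizable.

The abelianized relation matrix of $Q$ has, up to sign, the coprime entries $3m(k-1)$ and $2$. Its Smith normal form therefore begins with $1$. After a change of free basis, one generator is trivial in the abelianization. Apply the reductions with $j=2$. ∎

## 4. Proof of Theorem B

The geometric input is that a bundle of lens spaces over the circle supplies torsion while having Euler characteristic zero.

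### 4.1 The groups

Let $F$ be the free group on $y_1,\dots,y_r$. The group $G$ contains $G_0*\langle v\rangle$, where $G_0$ has unsolvable word problem and $v$ has infinite order. For each word $w_0$ in the generators of $G_0$, rewrite $[w_0,v]$ as a word $w\in[F,F]$. Each such $w$ is either trivial or of infinite order in $G$, and no algorithm decides which.

Choose $h>0$ with $h(k-1)\equiv1\pmod{7pn}$. In this section put $D=(h+1)^m-h^m$. Since $h+1\equiv hk$, we have $D\equiv h^m(k^m-1)\pmod{7pn}$. So $D/n$ is again an integer coprime to $n$.

Take generators $x,\mu,d,z_1,z_2$. Put $a=d^{D/343}$ and $b=d^{D/p^4}$, form the words (1), and set
$$s=a^7B,\quad\gamma=\gamma_1\gamma_2,\quad\nu=z_1^3,\quad\xi=z_2^3,\quad\widehat w=w(u_1,\dots,u_r),\quad Z=Y_1\nu Y_2^{-1}.$$
Let $\Pi_w$ be the group with these five generators and the relations
$$x^{3m}=1,\qquad x^\mu=x^{-1},\tag{4}$$
$$(d^h)^g=d^{h+1},\qquad(z_1s)^2=z_1^3,\qquad(z_2\gamma)^2=z_2^3,\qquad\mu\,[\widehat w,\xi]=Z.\tag{5}$$
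Abelianizing kills $x,d,z_1,z_2,\mu$ in turn, so $\Pi_w$ is perfect.

**Proposition 4.** *The group $\Pi_w$ is trivial if and only if $w=1$ in $G$.*

We prove the two directions separately.

### 4.2 If $w=1$ in $G$, then $\Pi_w=1$

**The frame.** Since $g^m=1$, applying the first relation of (5) $m$ times gives $d^{h^m}=d^{(h+1)^m}$. So $d^D=1$. The congruence $h+1\equiv hk\pmod n$ then shows that $(x,a,b)$ is a frame.

By (N1), $\gamma_1^7=\gamma_2^{p^2}=1$, so both $\gamma_i$ are powers of $\gamma$. Likewise $\langle s\rangle$ contains $a^7$, $A$ and $B$.

The element $\nu$ is a power of both $z_1$ and $z_1s$, so it commutes with $s$. Similarly, $\xi$ commutes with $\gamma$. Since $\widehat w$ also commutes with $\gamma$, the last relation of (5) shows that $Z$ inverts $\gamma_1$ and $\gamma_2$.

**The element $\widehat w$ is trivial.** If $Z$ inverts an element $f$, then
$$(f^{Y_1})^\nu=(f^{Y_2})^{-1}.\tag{6}$$
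Suppose also that $f\in\langle g\rangle$ acts by $(a,b)\mapsto(a^j,b)$ and commutes with $Y_2$. Then $Y_1^f=Y_1^{\,j}$, so $f^{Y_1}=fY_1^{1-j}$. Equation (6) becomes
$$Y_1^{\,j-1}=\nu f\nu^{-1}f.\tag{7}$$

Taking $f=\gamma_1$ and $j=50$ in (7) gives $A^{B^x}=\nu\gamma_1\nu^{-1}\gamma_1$. Taking $f=\gamma_2$ in (6) and using (2) gives $B^W=\gamma_2^{\,\nu}\gamma_2$. Both right sides commute with $s$, and hence with $A$ and $B$. So Lemma 2 applies.

Let $\mathcal R=\ker(F\to G)$. By Lemma 2, the map $F\to\Pi_w$ given by $y_j\mapsto u_j$ kills $[F,\mathcal R]$. Hopf's formula and $H_2(G)=0$ give
$$w\in\mathcal R\cap[F,F]=[F,\mathcal R].$$
Hence $\widehat w=1$. Therefore $Z=\mu$, and $Z$ inverts all of $\langle x\rangle$.

**The collapse.** The numbers 8 and 2 are squares modulo 343. By (N1), choose $\delta,\varepsilon\in\langle g\rangle$ that fix $b$ and satisfy $a^\delta=a^8$ and $a^\varepsilon=a^2$.

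The element $\varepsilon$ normalizes $\langle s\rangle$ and conjugates $Y_1$ to $Y_1^2$. Since the automorphism group of a cyclic group is abelian, we obtain:

$(*)$ Every power of $Y_1$ that normalizes $\langle s\rangle$ centralizes it.

The element $\delta$ commutes with $x$, $A$ and $b$, and hence with $Y_2$. By (7), $Y_1^7$ normalizes $\langle s\rangle$ and acts on it as $\delta^2$. By $(*)$, $a^{7\cdot64}=a^7$. Since $\gcd(441,343)=49$, this gives $A=1$.

Now $W=1$ and $Y_2=b$, so $\varepsilon$ commutes with $Y_2$. By (7), $Y_1$ normalizes $\langle s\rangle$, and by $(*)$ it centralizes $s$. Thus $\mu=Y_1\nu b^{-1}$ centralizes $s$ and inverts $g$. It follows that $s^{k^2}=s$, so $s=1$ by (N2).

Consequently $B=1$ and $z_1=1$, so $\mu=ab^{-1}$ has odd order. As $\mu$ inverts $x$, we get $x^2=1$. Since $3m$ is odd, $x=1$. The relations (5) now give $d=z_2=\mu=1$.

### 4.3 If $w\ne1$ in $G$, then $\Pi_w\ne1$

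We first record a fact. For $q\ge7$, let
$$J_q=\langle y,z\mid y^q=1,\ (zy)^2=z^3\rangle .$$
Then $\langle y,z^3\rangle=\langle y\rangle\times\langle z^3\rangle\cong\mathbb Z/q\times\mathbb Z$.

Indeed, $z^3$ is central, and the quotient by it is the hyperbolic $(2,3,q)$ triangle group $\Theta$, in which $y$ has order $q$. If $z^3$ had finite order, then $H_2(J_q;\mathbb Q)\cong H_2(\Theta;\mathbb Q)\cong\mathbb Q$. But $J_q$ has a balanced presentation and finite abelianization, so $H_2(J_q;\mathbb Q)=0$.

We now enlarge $S_1$ to a group in which all the relations (4) and (5) hold.

1. Take $d\in S_1$ from Lemma 3(3). Then $x^{3m}=1$ and $(d^h)^g=d^{h+1}$. The element $\widehat w$ has infinite order and commutes with $\gamma$. The orders of $s$ and $\gamma$ are $49p^2$ and $7p^2$.

2. In $S_1$, the elements $Y_1,Y_2,\gamma$ commute with $s\in L^3$, and $\langle\gamma^{Y_i}\rangle\cap L^3=1$. So $\langle s,\gamma^{Y_i}\rangle=\langle s\rangle\times\langle\gamma^{Y_i}\rangle$ for $i=1,2$. Adjoin an HNN letter $\nu$ that fixes $s$ and conjugates $\gamma^{Y_1}$ to $(\gamma^{Y_2})^{-1}$. Then $Z=Y_1\nu Y_2^{-1}$ inverts $\gamma$.

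3. Adjoin an HNN letter $\mu$ that inverts $x$. The element $\widehat w\mu^{-1}Z$ commutes with $\gamma$. It has infinite order, because its $\mu$-exponent sum is $-1$.

4. Adjoin an HNN letter $\xi$ that fixes $\gamma$ and conjugates $\widehat w$ to $\widehat w\mu^{-1}Z$. Both associated subgroups are $\langle\gamma\rangle\times\mathbb Z$. Now $\mu[\widehat w,\xi]=Z$.

5. Amalgamate with $J_{49p^2}$, identifying $(y,z^3)$ with $(s,\nu)$. Then amalgamate with $J_{7p^2}$, identifying $(y,z^3)$ with $(\gamma,\xi)$. This supplies $z_1$ and $z_2$.

Each step embeds the preceding group. So $\Pi_w$ maps to a group in which $x\ne1$. This proves Proposition 4. ∎

### 4.4 The manifolds

Complex conjugation of both coordinates of $S^3\subset\mathbb C^2$ induces an orientation-preserving diffeomorphism of the lens space $L(3m,1)$. It inverts the fundamental group. Its mapping torus is a closed orientable 4-manifold of Euler characteristic $0$, with fundamental group presented by (4).

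Take the connected sum with three copies of $S^1\times S^3$, one for each of $d,z_1,z_2$. Then perform surgery on four disjoint loops representing the relators (5), with any framings. The result is a closed orientable PL manifold $M_w$ with
$$\pi_1(M_w)=\Pi_w,\qquad\chi(M_w)=0-3\cdot2+4\cdot2=2 .$$
Only the last loop depends on $w$. A triangulation of $M_w$ is computable from $w$, as in Markov's construction (see [FHK]).

Since $\Pi_w$ is perfect, Poincaré duality shows that $M_w$ is an integral homology sphere. By (T3) and Proposition 4, it is homeomorphic to $S^4$ exactly when $w=1$ in $G$. That condition is undecidable.

Finally, let $M$ be any closed connected PL 4-manifold. If $\Pi_w=1$, then $M\#M_w$ is homeomorphic to $M$. Otherwise its fundamental group has larger rank than that of $M$, by Grushko's theorem. This proves Theorem B. ∎

## 5. Proof of Theorem C

The notation here is independent of the previous sections. Call a permutation $\tau$ of $\mathbb Z$ **piecewise affine** if there are $M\ge1$ and integers $c_r,d_r$ such that
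$$\tau(r+Mj)=c_r+d_rj\qquad(0\le r<M,\ j\in\mathbb Z).$$

**Lemma 5.** *(a) There is a piecewise affine permutation for which it is undecidable whether a given integer has finite orbit. (b) There is one with a non-recursive orbit.*

*Proof.* We use Minsky's theorem in the form stated in [Kaz, §2]. There are a non-recursive set $X$ and a deterministic two-counter machine such that the run from $(1,2^i,0)$ stops at $(0,0,0)$ if $i\in X$, and is infinite otherwise. The first coordinate is the state, and no command applies in state $0$. A command changes the state while incrementing a counter, decrementing a positive counter, or checking that a counter is zero.

Let $I$ be the set of states. Encode the configuration $(q,u,v)$ at time $h$ as $(q,2^u3^v5^h)$. The machine then extends to a partial map $f$ of $I\times\mathbb Z$. Its domain is a union of classes $\{q\}\times(r+6\mathbb Z)$. On each class it has the form
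$$(q,z)\mapsto(q',5cz),\qquad c\in\{1,2,3,\tfrac12,\tfrac13\}.$$
For (b), also put $f(0,z)=(0,5z)$.

Form the graph with an edge from each point of the domain to its image. A *dart* is an edge with a direction of traversal. Its *type* consists of that direction and the class containing the source of the edge. The darts of one type are parametrized by $j\in\mathbb Z$, and both endpoints are injective affine functions of $j$. So at most one dart of each type starts at a vertex $(q,z)$, and the set of types starting there is periodic in $z$.

Fix a cyclic order on the types. This cyclically orders the darts starting at each vertex. Let $\tau$ send a dart to the successor of its reverse. If there are $K$ types, identify the dart of type $i\in\{0,\dots,K-1\}$ and parameter $j$ with $i+Kj$. By the preceding paragraph, $\tau$ is a piecewise affine permutation.

Consider the vertices with $z\ne0$. Each application of $f$ raises the 5-adic valuation of $z$ by one, and $f$ is finite-to-one. So their components are trees, and each vertex has finitely many ancestors. Two vertices lie in the same component exactly when their forward orbits meet. A component is finite exactly when its forward orbits terminate.

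The permutation $\tau$ walks around each such tree. In particular, the darts in the finite subtree of ancestors of any vertex lie in a single $\tau$-orbit. Any two edges of a component lie in such a subtree. Hence the darts of each component form one orbit.

Now take the dart leaving the encoded input $(1,2^{2^i})$ along $f$. In case (a), its orbit is finite exactly when $i\in X$. In case (b), it lies in the orbit of the dart from $(0,1)$ to $(0,5)$ exactly when $i\in X$. ∎

**Lemma 6.** *For each piecewise affine $\tau$, the group $\Delta$ acts computably on $\Omega=\mathbb Z\times\{0,1\}$, with $(z,0)t^2=(\tau(z),0)$. There are finitely many $\Delta$-orbits, each is recursive, and all point stabilizers are finitely generated.*

*Proof.* Let $M'=\prod_r|d_r|$, and define
$$(z,0)t=(\tau(z),1),\qquad(z,1)t=(z,0),$$
$$(z,0)a=(z+M,0),\qquad(z,1)a=(z+M',1).$$
On layer $0$, the permutation $a^t$ adds $M'$. On layer $1$, it adds $d_r$ on the class $c_r+d_r\mathbb Z$. In both cases it commutes with $a$, so we have an action.

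There are only $M+M'$ orbits of $\langle a\rangle$, and each is an arithmetic progression. This gives the claims about $\Delta$-orbits.

Finally, $\Delta$ is an HNN extension of $\langle a,a^t\rangle\cong\mathbb Z^2$ with edge group $\langle a\rangle$. For a point stabilizer $U$, the set $U\backslash\Delta/\langle a\rangle$ is finite. So $U$ acts on the Bass–Serre tree with finite quotient and finitely generated vertex stabilizers. Hence $U$ is finitely generated. ∎

In these actions, given two points of one orbit, we can find a word carrying one to the other by exhaustive search.

*Proof of Theorem C(1).* Use Lemma 5(a). On at least one $\Delta$-orbit $\omega\Delta$, finiteness of $t$-orbits is undecidable. Let $U$ be the stabilizer of $\omega$. Then $\mathrm{Ord}_U(gtg^{-1})\ne0$ exactly when $\omega g$ has finite $t$-orbit. ∎

*Proof of Theorem C(2).* Use Lemma 5(b), and choose $\omega\in\Omega$ whose $t$-orbit $O$ is non-recursive. Let $U$ be its stabilizer.

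We have $\Gamma=\Delta*_{t=s^2}\langle s\rangle$. Its subgroup of even $s$-exponent sum is the double $\Gamma_0=\Delta*_{\langle t\rangle}\Delta^s$. Let $H=\langle U,U^s\rangle$, which is finitely generated. We claim that, for $g\in\Delta$,
$$g\,(g^s)^{-1}\in H\iff\omega g\in O.\tag{8}$$

If $\omega g\in O$, then $g=ut^j$ with $u\in U$. So $g(g^s)^{-1}=u(u^s)^{-1}\in H$.

For the converse, let $\Delta$ act on $\Omega\times\{\pm1\}$ through the first coordinate. Let $\iota$ be the involution that changes the sign exactly over $\Omega\setminus O$. It commutes with $t$. So letting $g^s$ act as $\iota g\iota$ extends the action to $\Gamma_0$.

The subgroup $H$ fixes $(\omega,1)$. If $\omega g\notin O$, then $g$ and $g^s$ send this point to $(\omega g,1)$ and $(\omega g,-1)$ respectively. Hence $g(g^s)^{-1}\notin H$. This proves (8), and so membership in $H$ is undecidable. ∎

**Remarks.** Membership is solvable in $\Delta$, because it is the fundamental group of a finite graph of finitely generated abelian groups [KWM]. So part (1) separates the order problem of [DVZ] from the membership problem.

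Part (2) also gives a free-by-cyclic group with unsolvable membership problem. Indeed, the map $\Gamma\to\mathbb Z$ with $a,s\mapsto1$ is injective on the edge groups $\langle a\rangle$ and $\langle t\rangle$. Bass–Serre theory, applied first to $\Delta$ and then to $\Gamma$, shows that its kernel is free of finite rank.
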